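\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newcommand{\id}{\mathrm{id}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Ex}{\mathbb E}

\begin{document}
\title{H\"older Singularities of Critical Invariant Circles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An invariant circle of a smooth area-preserving twist map with Diophantine
rotation number is either a smooth KAM circle, or its invariant measure has
power-law singularities. The power is bounded below by an absolute constant:
if the conjugacy to the rotation and its inverse are H\"older with an exponent
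close enough to $1$, then they are $C^\infty$. In particular, H\"older
singularities appear whenever a Diophantine circle of the standard map breaks up.
\end{abstract}

\section{Preliminaries}
\subsection{Discussion of the Results}

There are two classical models for the destruction of quasiperiodic motion.
In the dissipative one, a circle diffeomorphism acquires a critical point.
Graczyk and \'Swi\k{a}tek \cite{GS} showed that, for rotation numbers of
constant type, the invariant measure then has singularities of H\"older type,
with exponents bounded away from $1$. Their proof does not assume any
renormalization conjecture. It draws a definite amount of nonlinearity, at
every scale, from the critical point.

In the conservative model, an invariant circle of an area-preserving twist map
breaks up. The basic example is the standard map
\begin{equation}\label{std}
(x,y)\mapsto (x+y',y'),\qquad y'=y-\frac{k}{2\pi}\sin 2\pi x .
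\end{equation}
Power laws at the moment of breakup have been observed since the computations
of Shenker and Kadanoff \cite{SK} and MacKay \cite{Mc}; see also \cite{HKSY}
and \cite{OP}. Here, however, there is no critical point. The map stays an
analytic diffeomorphism, and the theory of critical circle maps does not apply
to the dynamics on the circle.

We prove that the power laws are nevertheless unavoidable. \emph{There is an
absolute constant $\delta_0>0$ with the following property. Suppose that the
dynamics on an invariant circle of a $C^\infty$ twist map is conjugate to a
Diophantine rotation by a homeomorphism $h$, and that $h$ and $h^{-1}$ are
H\"older with exponent $1-\delta_0$. Then $h$ is a $C^\infty$ diffeomorphism.}
The map need not be close to an integrable one, or to a fixed point of
renormalization.

The Main Theorem in Section~\ref{s:main} is more precise, and gives a power law
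at all small scales. In Section~\ref{s:cor} we apply it to the standard map. We
also deduce that a $C^2$ invariant circle with rotation number of constant type
is $C^\infty$.

\paragraph{Earlier work.}
By Birkhoff's theorem, invariant circles are Lipschitz graphs; see \cite{H2}.
Arnaud \cite{A} proved that the graph is $C^1$ if $h$ is bi-Lipschitz. For
non-differentiable invariant graphs, see \cite{W} and the references there.

KAM theory shows that $h$ is $C^\infty$, or analytic for an analytic map, once
it has sufficiently many derivatives; see Salamon and Zehnder \cite{SZ} and
Gonz\'alez-Enr\'{\i}quez and de la Llave \cite{GL}. The number of derivatives
required grows with the Diophantine exponent. Our threshold lies below one
derivative and does not depend on that exponent.

\paragraph{Description of the method.}
Orbits on an invariant circle minimize the action. Therefore the cubic term of
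the action is controlled by its quartic term, in the spirit of Glaeser's
inequality for non-negative functions \cite{G}. We use this to follow the
nonlinearity along an orbit by means of one additive quantity, the
\emph{charge}, which bounds the quartic term.

If the invariant measure is nearly uniform, at the appropriate scale, along a
piece of the orbit, then eliminating some variables from the action lowers the
charge on average. If it is not, we leave that piece alone and lose nothing.
Elimination of variables is the usual renormalization step for twist maps
\cite{Mc}. An entropy argument, suggested by the treatment of discrepancy in
\cite{GS}, shows that few scales are non-uniform when the H\"older exponents
are close to $1$. The charge thus decreases by a power of the length of the
orbit, and this makes $h$ almost affine over a range of scales.

An iteration of KAM type completes the proof. It is written in configuration
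space, as in \cite{SZ}, but its corrections come from smoothing the given
solution rather than from solving a cohomological equation.

\paragraph{Universality.}
The exponents of critical golden circles are conjectured to be universal
\cite{Mc,OP}. Computer-assisted proofs give a renormalization fixed point
\cite{AK} and non-smooth golden tori for a special class of Hamiltonians
\cite{Ko}. We use neither result. Our constant is universal, but very small.
Also, unlike the theorem of \cite{GS}, ours concerns the extreme exponents of
the measure. We do not prove that the measure is totally singular.

\subsection{Introduction}

\paragraph{Assumptions.}
Let $L:\mathbb R^2\to\mathbb R$ be a $C^\infty$ function with
\[
L(x+1,x'+1)=L(x,x'),\qquad B:=-\partial_1\partial_2L>0 .
\]
The twist map $F$ sends $(x,y)$ to $(x',y')$ when $y=-\partial_1L(x,x')$ and
$y'=\partial_2L(x,x')$. An \emph{invariant circle} $\Gamma$ is an invariant
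graph of a periodic Lipschitz function $\gamma$. On $\Gamma$ we have $x'=g(x)$,
where $g$ is the lift of a bi-Lipschitz circle homeomorphism. We assume that
its rotation number $\omega$ is Diophantine of exponent $\tau\ge1$:
\[
\inf\{q^\tau|q\omega-p| : p\in\mathbb Z,\ q\ge1\}>0 .
\]

\paragraph{The Hull Function.}
Let $\mu$ be the unique invariant probability measure of $g$. The \emph{hull
function} $h$ is the left-continuous inverse of the distribution function of
$\mu$. It is strictly increasing, carries Lebesgue measure to $\mu$, and
satisfies
\[
h(\theta+1)=h(\theta)+1,\qquad g(h(\theta))=h(\theta+\omega).
\]
It is continuous exactly when $g$ is minimal. We call $\Gamma$ a \emph{KAM
circle} if $h$ is a $C^\infty$ diffeomorphism. In that case $\gamma$ is
$C^\infty$ as well.

\paragraph{Continued Fractions.}
Let $q_n$ be the denominators of the convergents of $\omega$. Any $q_n$
consecutive points of an orbit of the rotation meet every closed arc of length
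$2/q_n$. The Diophantine condition gives $q_{n+1}=O(q_n^\tau)$. Hence every
orbit enters any given arc of length $r$ within $O(r^{-\tau})$ steps.

\section{Technical Tools}

\paragraph{Minimality.}
We recall a classical fact.

\begin{lem}\label{min}
Every finite segment of an orbit of $g$ minimizes $\sum L(x_j,x_{j+1})$ among
sequences with the same end points.
\end{lem}
\begin{proof}
Let $S'=\gamma$ and $L^*(x,x')=L(x,x')+S(x)-S(x')$. The derivative
\[
\partial_2L^*(x,x')=\partial_2L(x,x')-\partial_2L(g^{-1}(x'),x')
\]
has the sign of $x'-g(x)$. Both partial derivatives of $L^*$ vanish on the
graph of $g$, so $L^*$ is constant there. This constant is the minimum of $L^*$.
\end{proof}

\paragraph{Counting Lemma.}
We say that $\mu$ is \emph{$\varepsilon$-uniform} on $[x,x+d]$ if
\[
\left|\frac{\mu[x,x+\lambda d]}{\mu[x,x+d]}-\lambda\right|\le\varepsilon
\qquad\text{for } 0\le\lambda\le1 .
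\]

\begin{lem}\label{count}
For $\varepsilon\in(0,1)$ there are $c_1>0$ and $p\in\mathbb N$, depending only
on $\varepsilon$, with the following property. Suppose that $\mu$ has full
support and that $\mu(I)\le\Lambda|I|$ for all arcs with $|I|\ge2^{-k_0-p}$.
Let $\mathcal N(x)$ be the number of integers $k\in[2,k_0]$ such that $\mu$ is
not $\varepsilon$-uniform on $[x,x+2^{-k}]$. Then
\[
\int e^{c_1\mathcal N}\,d\mu\le\Lambda .
\]
\end{lem}
\begin{proof}
Choose $p$ with $2^{-p}\le\varepsilon/20$. We use the dyadic arcs and their
translates by $1/3$. Each arc of length $2^{-k}$ lies in an arc $D$ of
generation $k-2$ from one of these two systems. Put $f_D=\mu(D)/|D|$. Call $D$
\emph{uneven} if $|f_{D'}/f_D-1|>\varepsilon/20$ for one of its subarcs $D'$ of
generation $k+p$.

If $D\supset[x,x+2^{-k}]$ is not uneven, then
$2^k\mu[x,x+\lambda2^{-k}]/f_D$ is within $\varepsilon/6$ of $\lambda$. So $\mu$
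is $\varepsilon$-uniform on $[x,x+2^{-k}]$.

The mean of $f_{D'}/f_D$ over the subarcs is $1$. Thus the mean of
$\sqrt{f_{D'}/f_D}$ is at most $1$, and it is at most $e^{-c}$ if $D$ is
uneven, where $c=c(\varepsilon)>0$.

Fix one system and one residue class of generations modulo $p+2$. Let
$\mathcal N'(x)$ count the uneven arcs containing $x$ whose generation is in
this class and is at most $k_0-2$. Let $f$ be the density of $\mu$ on the arcs
of the next generation in the class. Induction over the generations gives
$\int\sqrt f\,e^{c\mathcal N'}dx\le1$. Therefore
\[
\int e^{c\mathcal N'}d\mu=\int fe^{c\mathcal N'}dx\le\sqrt\Lambda\le\Lambda .
\]
Finally, $\mathcal N$ is bounded by the sum of the $2p+4$ functions
$\mathcal N'$. Apply H\"older's inequality with $c_1=c/(2p+4)$.
\end{proof}

\paragraph{Regularity Lemma.}
We say that $h$ is \emph{$\varepsilon$-flat at scale $r$} if for every $\theta$
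there is $A>0$ such that
\[
|h(\theta+s)-h(\theta)-As|\le\varepsilon Ar\qquad\text{for }|s|\le r .
\]

\begin{lem}\label{reg}
Let $h$ be continuous, $m\ge1$ and $\kappa\in(0,1)$. There are
$\varepsilon,R_0>0$ with the following property. Suppose that, for some
$R<R_0$, we have $h(\theta+R)-h(\theta)\ge R^2$ for all $\theta$, and $h$ is
$\varepsilon$-flat at all scales in $[R^{1+\kappa},R]$. Then $h$ is a $C^m$
diffeomorphism.
\end{lem}
\begin{proof}
The notation is local to this proof. Fix an integer $k\ge m+2$, large in terms
of $m,\kappa,\tau$. Constants $C$ depend only on $k$. Take $K$ large in terms
of $k$, and put
\[
\nu=K^{-k},\qquad \varepsilon=\nu/K .
\]
The number $R_0$ is chosen last, and may depend on $L$ and $\Gamma$.

Write $|f|_{j,r}(\theta)=\max_{i\le j}r^i|f^{(i)}(\theta)|$. Let $S_r$ be
convolution with $r^{-1}\chi(\cdot/r)$, where $\chi$ is a smooth kernel on
$[-1,1]$ that reproduces polynomials of degree at most $k$. Then
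\begin{equation}\label{smooth}
|S_rf|_{k+2,r}(\theta)\le C\sup_{|s-\theta|\le r}|f(s)| .
\end{equation}

\emph{Step 1. Charts.}
A \emph{chart at scale $r$} is a lift $u$ of a smooth circle diffeomorphism
such that
\[
r^{j-1}|u^{(j)}|\le\nu u'\quad(2\le j\le k+2),\qquad
h=u\circ(\id+w),\quad|w|\le\nu r .
\]
By flatness and (\ref{smooth}), the function $u=S_Rh$ satisfies, at each
$\theta$,
\[
|u'-A|\le C\varepsilon A,\qquad R^{j-1}|u^{(j)}|\le C\varepsilon A,\qquad
|u-h|\le C\varepsilon AR .
\]
So it is a chart at scale $R$.

Let $u$ be a chart at scale $r\le R$. Put
\[
r_+=r/K,\qquad S=S_{r_+},\qquad v=Sw,\qquad u_+=u\circ(\id+v).
\]
Note that $|v'|_{k+1,r_+}\le CK\nu\le1/2$. We claim that $u_+$ is a chart at
scale $r_+$ provided that
\begin{equation}\label{either}
h\text{ is $\varepsilon$-flat at scale }r_+,\qquad\text{or}\qquad
\osc w\le\varepsilon r_+ .
\end{equation}

In either case, $w$ is within $C\varepsilon r_+$ of an affine function on each
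interval $[\theta-r_+,\theta+r_+]$. To see this in the first case, let
$|x|\le r_+$ and $z=x+w(\theta+x)-w(\theta)$. Then $|z|\le2r_+$, and with
$U=u'(\theta+w(\theta))$ we have
\[
U\bigl(z+O(\varepsilon r_+)\bigr)=h(\theta+x)-h(\theta)
=A\bigl(x+O(\varepsilon r_+)\bigr).
\]
Taking $x=r_+$ gives $A/U\le3$. Hence $z=(A/U)x+O(\varepsilon r_+)$.

Now (\ref{smooth}) yields $|v-w|\le C\varepsilon r_+$ and
$r_+^{j-1}|v^{(j)}|\le C\varepsilon$ for $2\le j\le k+2$. Each term in the
chain rule for $u_+^{(j)}$ contains a derivative of order at least two of $u$
or of $v$. Thus $r_+^{j-1}|u_+^{(j)}|\le C\varepsilon u_+'$. Also
$|w_+|\le2|v-w|\le C\varepsilon r_+$. Since $C\varepsilon\le\nu$, the claim
follows.

\emph{Step 2. Errors.}
For a chart $u$ at scale $r\le R$, set
\[
G(s,t)=L(u(s),u(t+\omega)),\qquad a=-\partial_1\partial_2G,\qquad
a_\theta=a(\theta,\theta).
\]
Thus $a(s,t)=u'(s)u'(t+\omega)B(u(s),u(t+\omega))$. We have
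$ru'(\theta)\le C(h(\theta+r)-h(\theta-r))$, which tends to zero uniformly with
$R_0$. Consequently, for small $R_0$,
\begin{equation}\label{aconst}
r^i|D^i(a-a_\theta)|\le C\nu a_\theta
\qquad(0\le i\le k+1,\quad |s-\theta|,|t-\theta|\le r).
\end{equation}

Given a smooth periodic function $\pi$, define
\begin{align*}
X(s,\xi)&=-\partial_1G(s,s+\xi)-\pi(s),\\
Y(s,\xi)&=\partial_2G(s,s+\xi)-\pi(s+\xi+\omega)-X(s,\xi),
\end{align*}
and let $\alpha=X(\cdot,0)$, $\beta=Y(\cdot,0)$. Then
\begin{equation}\label{XY}
X=\alpha(s)+a_1\xi,\qquad
Y=\beta(s+\xi)+\xi\int_0^1\alpha'(s+\lambda\xi)\,d\lambda+a_2\xi^2 ,
\end{equation}
where
\[
a_1=\int_0^1a(s,s+\lambda\xi)\,d\lambda,\qquad
a_1+a_2\xi=\int_0^1a(s+\lambda\xi,s+\xi)\,d\lambda .
\]
The function $a_2$ is an average of first derivatives of $a$. So
$r^i|D^ia_2|\le Ca_\theta/r$ for $i\le k$ in the region of (\ref{aconst}).

From now on $\xi(\theta)=w(\theta+\omega)-w(\theta)$. Put
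$P=(u'\cdot\gamma\circ u-\pi)\circ(\id+w)$. The invariance of $\Gamma$ says that
\begin{equation}\label{inv}
P=X(\id+w,\xi),\qquad P(\cdot+\omega)-P=Y(\id+w,\xi).
\end{equation}
We measure the errors by
\[
\A=\sup|\alpha|_{k+1,r},\qquad
\B^2=\sup_\theta\, ra_\theta|\beta|_{k,r}(\theta),\qquad
p=\sup_\theta a_\theta|\xi(\theta)| ,
\]
and put $\mathcal E=\A+\sqrt\nu\,\B$.

\emph{Step 3. The twist gives $p\le C\mathcal E$.}
Let $P_*=\max|P|$. By (\ref{XY}) and (\ref{inv}), $p\le2(P_*+\A)$. We may
therefore assume that $P_*>4\A$. Suppose that $P(\theta_0)=P_*$; the case of
the other sign is the same.

Let $\theta_j=\theta_0+j\omega$. As long as $P(\theta_j)\ge P_*/2$, we have
$\xi(\theta_j)\ge P_*/(8a_{\theta_j})$. The sums of $\xi$ along the orbit are
at most $2\nu r$. So there is a first $J$ with $P(\theta_J)<P_*/2$, and
\[
\sum_{j<J}\frac1{a_{\theta_j}}\le\frac{16\nu r}{P_*}.
\]
By (\ref{XY}) and (\ref{inv}),
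\[
\frac{P_*}2\le\sum_{j<J}\frac{C(\B^2+P_*^2)}{ra_{\theta_j}}
\le\frac{C\nu(\B^2+P_*^2)}{P_*}.
\]
Hence $P_*\le C\sqrt\nu\,\B$.

\emph{Step 4. The errors decrease.}
Assume (\ref{either}), and equip $u_+$ with
\[
\pi_+=(1+v')\bigl(\pi\circ(\id+v)+SP\bigr).
\]
Let $\zeta=S\xi=v(\cdot+\omega)-v$. The chain rule and (\ref{inv}) give
\[
\alpha_+=(1+v')R_1,\qquad \beta_+=(1+v'(\cdot+\omega))R_2+\zeta'R_1,
\]
where
\[
R_1=X(\id+v,\zeta)-S[X(\id+w,\xi)],\qquad
R_2=Y(\id+v,\zeta)-S[Y(\id+w,\xi)].
\]
For $j\in\{k,k+1\}$ and any continuous $z$ with $|z|\le\nu r$, we have
\begin{equation}\label{comm}
\bigl|f\circ(\id+Sz)-S[f\circ(\id+z)]\bigr|_{j,r_+}(\theta)
\le C\nu\sup_{|s-\theta|\le r}|f|_{j,r}(s).
\end{equation}
Indeed, normalize the supremum to be $1$, and let $f_0$ be the Taylor
polynomial of $f$ at $\theta$ of degree $k-1$. Within distance $3r_+$ of
$\theta$ we have $|f-f_0|_{j,r_+}\le CK^{-k}=C\nu$. For $f_0$ itself, replacing
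$z$ by $0$ changes each of the two terms by at most $C\nu$, and $Sf_0=f_0$.

Apply (\ref{comm}) to $\alpha$ with $z=w$, and to $\beta$ with
$z=w(\cdot+\omega)$. By (\ref{smooth}),
\[
|\zeta|_{k+2,r_+}(\theta)\le C\min(p/a_\theta,\ \nu r).
\]
In $R_1$, the constant part $a_\theta$ of $a_1$ cancels because $\zeta=S\xi$,
and the rest is bounded by (\ref{aconst}). In $R_2$, the last two terms of $Y$
are bounded directly. We obtain
\[
|R_1|_{k+1,r_+}\le C\nu(\A+p),\qquad
|R_2|_{k,r_+}(\theta)\le C\,\frac{\nu\B^2+p(\A+p)}{ra_\theta}.
\]
The new weight $a_\theta$ is comparable to the old one. Together with Step~3
this gives $\A_+\le C\nu\mathcal E$ and $\B_+\le C\mathcal E$. Therefore
\begin{equation}\label{decay}
\mathcal E_+\le C\sqrt\nu\,\mathcal E\le K^{1-k/2}\mathcal E .
\end{equation}

\emph{Step 5. Conclusion.}
Start with $u_0=S_Rh$ and $\pi_0=0$, and put $r_n=K^{-n}R$. We have
$R/2\le u_0'\le1/R$, so $\mathcal E_0\le R^{-2}$ if $R_0$ is small. As long as
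the construction continues, $u_n'\ge2^{-n-1}R$, and hence $a_\theta\ge R^2r_n$.
By Step~3 and (\ref{decay}),
\[
|\xi_n|\le Cr_n^{-5}(r_n/R)^{k/2-1}.
\]
The first alternative in (\ref{either}) holds while $r_{n+1}\ge R^{1+\kappa}$.
After that, $r_n\le R^{1+\kappa/2}$, so $r_n/R\le r_n^{\kappa/(2+\kappa)}$. If
$k$ was taken large enough, it follows that
\[
|\xi_n|\le r_n^{(m+2)(\tau+1)+1}.
\]
Given $\theta$ and $\theta'$, choose $j=O(r_n^{-(m+2)\tau})$ with
$\theta+j\omega\in[\theta',\theta'+r_n^{m+2}]$ modulo~$1$. Since $\id+w_n$ is
increasing,
\[
w_n(\theta')\le w_n(\theta+j\omega)+r_n^{m+2}\le w_n(\theta)+2r_n^{m+2}.
\]
Thus $\osc w_n\le2r_n^{m+2}$. The second alternative in (\ref{either}) holds,
and the construction never stops.

The same bound and (\ref{smooth}) give $\|v_n'\|_{C^m}=O(r_n)$, which is
summable. From
\[
\log u_{n+1}'=(\log u_n')\circ(\id+v_n)+\log(1+v_n')
\]
we see that the functions $\log u_n'$ are bounded in $C^m$. Since $u_n\to h$
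uniformly, $h$ is a $C^m$ diffeomorphism.
\end{proof}

\section{Singularities of the Invariant Measure}\label{s:main}

\paragraph{Arcs of equal measure.}
We compare the longest and the shortest arcs of measure $r$:
\[
\Omega(r)=\frac{\sup_\theta\,(h(\theta+r)-h(\theta))}
{\inf_\theta\,(h(\theta+r)-h(\theta))}.
\]
For a KAM circle, $\Omega$ is bounded. The mean of $h(\theta+r)-h(\theta)$ is
$r$. Subdividing an interval of length $s\ge r$, we get
\begin{equation}\label{mono}
\Omega(s)\le2\Omega(r),\qquad
\frac{s}{2\Omega(r)}\le h(\theta+s)-h(\theta)\le2\Omega(r)s .
\end{equation}

\begin{main}
There is an absolute constant $\delta\in(0,1)$ with the following property. Let
$\Gamma$ be an invariant circle of a $C^\infty$ twist map, with rotation number
Diophantine of exponent $\tau$. If $\Gamma$ is not a KAM circle, then:
\begin{enumerate}
\item $\Omega(r)>r^{-\delta}$ for $r=q_n^{-5}$ and all large $n$;
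\item there is $c>0$ such that $\Omega(r)\ge c\,r^{-\delta/\tau}$ for all small
$r$;
\item $h$ and $h^{-1}$ are not both H\"older continuous with exponent
$1-\delta/3$.
\end{enumerate}
\end{main}

\paragraph{Reduction of the Main Theorem.}
We will prove the following statement, which uses no arithmetic condition.

\begin{prop}\label{flat}
There is an absolute constant $\kappa\in(0,1/10)$ such that the following holds
with $\delta=\kappa/1000$. Let $h$ be continuous and $\varepsilon>0$. If $q$ is
a sufficiently large denominator of $\omega$ and
\begin{equation}\label{hyp}
\Omega(q^{-5})\le q^{5\delta},
\end{equation}
then $h$ is $\varepsilon$-flat at all scales in
$[q^{-1+\kappa/2},q^{-1+\kappa}]$.
\end{prop}

Let us derive the Main Theorem. Suppose that (\ref{hyp}) holds for infinitely
many denominators. Then $h$ is continuous, because a jump would give
$\Omega(r)\ge c/r$.

Put $R=q^{-1+\kappa}$. Then $R^{1+\kappa/2}\ge q^{-1+\kappa/2}$, and
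$h(\theta+R)-h(\theta)\ge R^2$ by (\ref{mono}). Proposition~\ref{flat} and
Lemma~\ref{reg} show that $h$ is a $C^1$ diffeomorphism. It is then
$\varepsilon$-flat at all small scales, for every $\varepsilon$. So
Lemma~\ref{reg} applies with every $m$, and $\Gamma$ is a KAM circle. This
proves the first assertion.

If $q_{n+1}^{-5}<r\le q_n^{-5}$, then $\Omega(r)\ge q_n^{5\delta}/2$ by
(\ref{mono}). This gives the second assertion. The H\"older conditions in the
third would imply $\Omega(r)=O(r^{-5\delta/6})$, contrary to the first.

\section{Proof of the Main Theorem}

It remains to prove Proposition~\ref{flat}. Let $N$ be a large absolute
constant, a multiple of $6$. In this section $C$ and $c$ denote absolute
constants \emph{independent of $N$}. The same applies to the symbols $O(\cdot)$
in Sections~\ref{s:merge} and~\ref{s:cells}. Put
\[
K=N^8,\qquad M=N^{36}.
\]
Let $c_1$ be given by Lemma~\ref{count} for $\varepsilon=1/K$. Choose
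$c_2\in(0,1)$ so that
\begin{equation}\label{c2}
1-\frac1{2N}\le e^{-c_2},\qquad 1-\frac{1-e^{-c_1}}M\le e^{-2c_2},
\end{equation}
and define $\kappa=c_2/(18\log M)$.

Assume (\ref{hyp}), with $q$ large in terms of $L$, $\Gamma$ and $N$. Put
\[
\eta=q^{-5},\qquad\Lambda=q^{10\delta}=q^{\kappa/100},\qquad
n=\lceil2\Lambda^3q^{1+\kappa}\rceil\le q^2 .
\]
By (\ref{mono}),
\begin{equation}\label{bilip}
s/\Lambda\le h(\theta+s)-h(\theta)\le\Lambda s\qquad(s\ge\eta).
\end{equation}

\subsection{The Action near an Orbit}

\paragraph{Choice of the orbit.}
Let $\mathcal N(x)$ count the powers of two $d\in[q^{-3},1/4]$ for which $\mu$
is not $1/K$-uniform on $[x,x+d]$. By (\ref{bilip}), $\mu(I)\le\Lambda|I|$
whenever $|I|\ge\eta$. By Lemma~\ref{count} and the invariance of $\mu$, there
is $\theta_0$ such that the points $x_j=h(\theta_j)$, with
$\theta_j=\theta_0+j\omega$, satisfy
\begin{equation}\label{orbit}
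\sum_{j=0}^ne^{c_1\mathcal N(x_j)}\le(n+1)\Lambda .
\end{equation}

\paragraph{A positive Jacobi field.}
Put $b_j=B(x_j,x_{j+1})$. The linearized equation of motion is
\begin{equation}\label{jac}
-b_{j-1}\psi_{j-1}
+\bigl(\partial_2^2L(x_{j-1},x_j)+\partial_1^2L(x_j,x_{j+1})\bigr)\psi_j
-b_j\psi_{j+1}=0 .
\end{equation}
The numbers $u_j=(h(\theta_j+\eta)-x_j)/\eta$ lie in
$[\Lambda^{-1/2},\Lambda^{1/2}]$. By Taylor's formula, they solve (\ref{jac})
up to $O(\eta\Lambda)$. Substituting $\psi_j=u_j\chi_j$ in (\ref{jac}) gives
\[
b_ju_ju_{j+1}(\chi_{j+1}-\chi_j)-b_{j-1}u_{j-1}u_j(\chi_j-\chi_{j-1})
=O(\eta\Lambda^{3/2})\chi_j .
\]
Take $\chi_0=\chi_1=1$. Since $n^2\eta\Lambda^3\to0$, two summations and
induction give $1/2\le\chi_j\le2$ for $0\le j\le n$. We thus have a solution of
(\ref{jac}) with $\Lambda^{-1}\le\psi_j\le\Lambda$.

\paragraph{Normalization.}
Put
\[
t_j=\frac1{b_j\psi_j\psi_{j+1}}\in[\Lambda^{-3},\Lambda^3],\qquad
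\sigma_j=\sum_{0\le i<j}t_i .
\]
The \emph{length} of an interval of times $[i,j]$ will always mean
$\sigma_j-\sigma_i$. Likewise, an \emph{affine} function of time is one that is
affine in $\sigma$.

By the equation of motion and (\ref{jac}), there are quadratic polynomials
$S_j$ such that
\[
W_j(x,y):=L(x_j+\psi_jx,\ x_{j+1}+\psi_{j+1}y)+S_j(x)-S_{j+1}(y)
\]
equals $(y-x)^2/2t_j$ up to terms of order at least three.

The neighboring orbits on $\Gamma$ give the \emph{leaves}
\[
z_j(s)=\frac{h(\theta_j+s)-x_j}{\psi_j},\qquad s\ge0 .
\]
Each $z_j$ is continuous and strictly increasing, with $z_j(0)=0$. The momenta
of a leaf are
\[
p_j(s)=-\partial_1W_j(z_j,z_{j+1})=\partial_2W_{j-1}(z_{j-1},z_j).
\]

\begin{defi}
A \emph{link} consists of an interval of times $[a,b]$, of length $t$, a number
$e>0$ called its \emph{charge}, and a smooth function
\[
W(x,y)=\frac{(y-x)^2}{2t}+V(x,y)\qquad\text{on the square }\
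|x|,|y|\le\frac1{K\sqrt{et}} .
\]
We require the following.
\begin{itemize}
\item[(L1)] The Taylor series of $V$ at $0$ starts in degree at least three.
Its quartic term $Q$ satisfies $|Q(1,1)|\le e$. On the square, $|D^4V|\le Ke$
and $|D^5V|\le Ke\sqrt{et}$.
\item[(L2)] Each value $W(x,y)$ equals $\sum_{a\le j<b}W_j$, evaluated on some
sequence with end values $x$ and $y$.
\item[(L3)] Suppose that the end values $(z_a,z_b)$ of a leaf lie in the
square. Then $p_a=-\partial_1W$ and $p_b=\partial_2W$ at that point. Moreover,
on $[a,b]$ the leaf differs from the affine interpolation of its end values by
at most $K\sqrt{et}\,\max(z_a,z_b)^2$.
\end{itemize}
\end{defi}

No bound is imposed on the cubic term. Each $W_j$ defines a link on $[j,j+1]$
with charge $\Lambda^7$. We start with these links and gradually replace groups
of consecutive links by single ones. The charge of a union of links is the sum
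of their charges.

\subsection{Merging Lemma}\label{s:merge}

The constants in the next lemma depend neither on $K$ nor on the number of
links.

\begin{lem}\label{merge}
Let $J=[a,b]$ and $\hat J\supset J$ be unions of consecutive links. Let $J$
have length $t$. Suppose that $\hat J$ extends $J$ on each side by a length in
$[t/2,2t]$, and that all links in $\hat J$ have length at most $K^{-4}t$. Let
$E$ be at least the charge of $\hat J$, and put $\rho=\sqrt{Et}$.

Then there is a smooth function $W=(y-x)^2/2t+V$ on the square
$|x|,|y|\le c/\rho$ which satisfies \textup{(L2)}. Its germ at $0$ does not
depend on $E$, the Taylor series of $V$ starts in degree at least three, and
\[
|\partial_1\partial_2W|\le C/t,\qquad|D^4V|\le CE,\qquad|D^5V|\le CE\rho .
\]
Consider a leaf with $Z=\max(z_a,z_b)\le c/\rho$, and let $\ell$ be the affine
interpolation of its end values. Then $p_a=-\partial_1W(z_a,z_b)$ and
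$p_b=\partial_2W(z_a,z_b)$. For all times $i,j\in J$,
\begin{equation}\label{leaf}
|z_j-\ell(\sigma_j)|\le C\rho Z^2,\qquad
|z_i-z_j|\le C\Bigl(\sqrt{|\sigma_i-\sigma_j|/t}+K^{-1}\Bigr)Z .
\end{equation}
\end{lem}
\begin{proof}
Index the links of $\hat J$ by $\alpha$. Let $H$ be the space of real functions
$x$ on the end points of the links of $J$. Extend each $x$ affinely across the
two margins of $\hat J$, with value zero at the ends of $\hat J$. Let
$\Delta_\alpha x$ be its increment across the link $\alpha$, and set
\[
\|x\|^2=t\sum_\alpha\frac{(\Delta_\alpha x)^2}{t_\alpha}.
\]
Then
\begin{equation}\label{short}
\max|x|\le3\|x\|,\qquad|\Delta_\alpha x|\le K^{-2}\|x\|,\qquad
\sqrt{e_\alpha t_\alpha}\le K^{-2}\rho .
\end{equation}
In particular, all the link functions are defined on the ball $\|x\|\le1/\rho$.
On this ball, write
\[
\Phi(x):=t\sum_\alpha W_\alpha=\tfrac12\|x\|^2+\Phi_3(x)+U(x),
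\]
where $\Phi_3$ is the cubic Taylor term.

Take $v\in H$, and let $v_\alpha$ be its value at the left end of the link
$\alpha$. By (L1), the fourth derivative of $V_\alpha$ at $x$ in the direction
$v$ equals
\[
24Q_\alpha(1,1)v_\alpha^4
+O\bigl(Ke_\alpha|\Delta_\alpha v|\,\|v\|^3\bigr)
+O\bigl(Ke_\alpha\sqrt{e_\alpha t_\alpha}\,\|x\|\,\|v\|^4\bigr).
\]
By (\ref{short}), this is $O(e_\alpha\|v\|^4)$. The fifth derivative is
$O(e_\alpha\rho\|v\|^5)$. Summation and polarization give
\[
\|D^4U\|\le C\rho^2,\qquad\|D^5U\|\le C\rho^3 .
\]

By (L2) and Lemma~\ref{min}, $\Phi\ge0$. Apply this at $x$ and $-x$, with
$\|x\|=1/\rho$. It gives $|\Phi_3(x)|\le C\rho^{-2}$. Homogeneity and
polarization yield
\[
\|D^3\Phi_3\|\le C\rho .
\]
Thus $\rho^2\Phi(x/\rho)=\frac12\|x\|^2+\Psi(x)$, where $\Psi$ vanishes at $0$
together with its first two derivatives, and has $C^5$ norm at most $C$ on the
unit ball.

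Decompose $x=\ell+v$, where $\ell$ is affine on $J$ and $v$ vanishes at $a$ and
$b$. This decomposition is orthogonal, and $\|\ell\|$ is comparable to
$\max(|x_a|,|x_b|)$. In the rescaled variables, the equation for a critical
point in $v$ is $v=-\nabla_v\Psi(\ell+v)$. For small $\ell$, its right side is
a contraction on a ball of absolute radius. Returning to the original
variables, for $|x_a|,|x_b|\le c/\rho$ we get a critical point $v(\ell)$ with
\[
\|v(\ell)\|\le C\rho\|\ell\|^2 .
\]
It is the only one in a ball $\|v\|\le c'/\rho$, and it lies in the interior of
that ball.

The first derivative of $\Phi(\ell+v(\ell))$ is
$\partial_\ell\Phi(\ell+v(\ell))$. Implicit differentiation therefore bounds
its derivatives of order $j\le5$ by $C\rho^{j-2}$.

Let $W(x_a,x_b)$ be the sum of the $W_\alpha$ over the links of $J$ alone,
evaluated at $\ell+v(\ell)$. It differs from $\Phi(\ell+v(\ell))/t$ by the
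contributions of the two margins. Each of these depends on just one of
$x_a,x_b$. By the estimates for single links, their fourth and fifth
derivatives are bounded by $CE$ and $CE\rho$. The assertions about $W$ follow.

By (L3), a leaf that lies in the ball $\|x\|\le1/\rho$ is a critical point in
$v$. Now increase $s$ from zero. The end values of the leaf are monotone in
$s$. By continuity and uniqueness, the leaf equals $\ell+v(\ell)$ at the ends
of the links for as long as $Z\le c/\rho$. This gives the formulas for the
momenta.

The piecewise affine interpolation of $\ell+v(\ell)$ satisfies (\ref{leaf}), by
the bound on $v(\ell)$ and the Cauchy--Schwarz inequality. Inside a link, the
leaf differs from this interpolation by at most $CK^{-1}\rho Z^2$, by (L3) and
(\ref{short}). This proves (\ref{leaf}).
\end{proof}

\subsection{Good and Bad Cells}\label{s:cells}

\paragraph{Cells.}
Let $m$ be the largest integer with $\Lambda^4M^m\le q^{1+\kappa}$. For
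$0\le i\le M^m$, let $j(i)$ be the first time with $\sigma_j\ge i\Lambda^4$.
Note that $j(i)\le n$. For $0\le l\le m$, the \emph{cells of level $l$} are the
intervals
\[
[\,j(iM^l),\ j((i+1)M^l)\,],\qquad 0\le i<M^{m-l}.
\]
Their lengths are within $\Lambda^3$ of $\Lambda^4M^l$. A cell $I$ of positive
level has $M$ \emph{children}, the cells of the preceding level that it
contains. If $uM$ and $vM$ are integers, $I[u,v]$ denotes the union of the
children numbered $uM+1,\dots,vM$.

We treat the levels in increasing order. When we reach a cell $I$, each of its
links lies in one child. Let $T$ be the length of $I$, let $E$ be its charge at
that moment, and put
\[
\rho(I)=\sqrt{ET},\qquad r(I)=\frac1{N^2\rho(I)} .
\]
A time is \emph{central} in $I$ if it is within length $T/20$ of the midpoint
of $I$.

\begin{lem}\label{harnack}
Let $i,j$ be central in $I$, and suppose that $0<z_j(s)\le c/\rho(I)$. Then
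\[
\frac{z_i(s)}{z_j(s)}
=1+O\Bigl(\frac{|\sigma_i-\sigma_j|}T+\rho(I)z_j(s)\Bigr).
\]
If $i$ and $j$ lie in the same child, this ratio is also $1+O(1/K)$.
\end{lem}
\begin{proof}
Apply Lemma~\ref{merge} with $J=I[1/3,2/3]$ and $\hat J=I$. Both end values of
the leaf are positive. So $\ell(\sigma_j)\ge Z/4$, and (\ref{leaf}) gives
$z_j\ge Z/5$ as long as $\rho(I)Z$ is below a small absolute constant. Since
$Z$ and $z_j$ increase continuously with $s$, the hypothesis keeps $Z$ in that
range. Both claims now follow from (\ref{leaf}).
\end{proof}

\begin{defi}
For a time $j\in I$, let $d_j(I)$ be the power of two that lies in
$[4\psi_jr(I),8\psi_jr(I))$. The cell $I$ is \emph{good} if each child contains
a time $j$ such that $\mu$ is $1/K$-uniform on $[x_j,x_j+d_j(I)]$. Otherwise
$I$ is \emph{bad}.
\end{defi}

\begin{lem}\label{cell}
Let $I$ be good, and let $E(I')$ denote the charges of its children. The links
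in $J=I[\frac12,\frac12+\frac1N]$ can be replaced by a single link in such a
way that the charge of $I$ becomes $\sum_{I'}w(I')E(I')$, where
\[
N^{-2}\le w(I')\le N,\qquad\frac1M\sum_{I'}w(I')^2\le1-\frac1{2N}.
\]
\end{lem}
\begin{proof}
Write $\rho=\rho(I)$, $r=r(I)$ and $J=[a,b]$. Let $J_-=[a',a]$ and $J_+=[b,b']$
be the adjacent intervals made of $M/N^2$ children each. Enlarge each of
$J_-,J,J_+$ to three times as many children, symmetrically. Denote the charges
of the enlargements by $E_-,E_0,E_+$.

Lemma~\ref{merge} applies to all three intervals, because $2N^2/M\le K^{-4}$.
It gives functions $W_-,W,W_+$, with quartic Taylor terms $Q_-,Q,Q_+$. The
coefficients of these terms are bounded by $CE_-$, $CE_0$ and $CE_+$,
respectively. Applying the lemma with the full charge $E$, we see that all
three functions are defined for $|x|,|y|\le c/\rho$. There, their mixed second
derivatives are $O(N^2/T)$ and their fifth derivatives are $O(E\rho)$.

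Define $s_0$ by $z_a(s_0)=r$. Let $i$ be one of $a',a,b,b'$. By
Lemma~\ref{harnack},
\[
\lambda_i:=z_i(s_0)/r=1+O(1/N).
\]
In a child containing $i$, choose a time $j$ as in the definition of a good
cell. We have $\mu[x_j,x_j+\psi_jz_j(s)]=s$ and $z_j(s_0)\le2r$. Uniformity
shows that, on $[0,s_0]$, the function $z_j(s)$ is within $O(r/K)$ of a
multiple of $s$. By the last assertion of Lemma~\ref{harnack}, so is $z_i(s)$.
Taking $\zeta=z_a(s)\in[0,r]$ as the parameter, we obtain
\[
z_i=\lambda_i\zeta+O(r/K).
\]

The two formulas for the momentum $p_a$ give
\[
\partial_2W_-(z_{a'},\zeta)+\partial_1W(\zeta,z_b)=0 .
\]
Using only the bounds on the mixed derivatives, we deduce that
\[
\partial_2W_-(\lambda_{a'}\zeta,\zeta)+\partial_1W(\zeta,\lambda_b\zeta)
=O\Bigl(\frac{N^2r}{KT}\Bigr)\qquad(0\le\zeta\le r).
\]
The left side is a cubic polynomial in $\zeta$, up to $O(E\rho r^4)$. The
leading coefficient of a cubic polynomial is at most $Cr^{-3}$ times its
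maximum modulus on $[0,r]$. Hence
\[
|\partial_2Q_-(\lambda_{a'},1)+\partial_1Q(1,\lambda_b)|
\le C\Bigl(\frac{N^2}{KTr^2}+E\rho r\Bigr)\le\frac{CE}{N^2}.
\]
Since $\lambda_b=1+O(1/N)$, it follows that
\[
|\partial_1Q(1,1)|\le C\bigl(N^{-2}E+N^{-1}E_0+E_-\bigr).
\]
The same argument at $b$, with parameter $z_b$, bounds $\partial_2Q(1,1)$, with
$E_+$ in place of $E_-$. By Euler's identity,
\[
|Q(1,1)|\le e:=C_0\bigl(N^{-2}E+N^{-1}E_0+E_-+E_+\bigr),
\]
where $C_0\ge1$ is absolute.

We have $E\le N^2e$ and $K\ge CN^3$. So the conclusions of Lemma~\ref{merge}
imply that $W$ defines a link on $J$ with charge $e$.

The weight $w(I')$ is now the sum of the following terms: $1$ if $I'$ is not in
$J$; $C_0N^{-2}$ in all cases; $C_0N^{-1}$ on the enlargement of $J$; and $C_0$
on each of the enlargements of $J_\pm$. The interval $J$ contains a proportion
$1/N$ of the children, and its enlargement a proportion $3/N$. The enlargements
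of $J_\pm$ together contain a proportion $6/N^2$. Thus the mean of $w^2$ is at
most $1-1/N+C/N^2$. This proves the lemma for large $N$.
\end{proof}

The constant $N$ is now fixed.

\subsection{Decay of the Charge}

At the levels $1,\dots,m-1$, apply Lemma~\ref{cell} to the good cells and leave
the bad cells unchanged. Put $w=1$ on the children of bad cells, and on the
children of the top cell $I_m$. Let $T$ be the length of $I_m$ and $E$ its
resulting charge.

\begin{lem}\label{gain}
We have $E\le Tq^{-8\kappa}$. Consequently, $\rho(I_m)\le2q^{1-3\kappa}$.
\end{lem}
\begin{proof}
We first locate the scales $d_j(I)$. A cell of level zero has charge at most
$\Lambda^{15}$. Hence a cell of level $l$ has charge at most
$\Lambda^{15}(NM)^l$, and $\rho(I)\le q^2$ for all cells of positive level. At
level one, $\rho(I)\ge\Lambda^5$. If a child $I'$ of $I$ has positive level,
then $w\ge N^{-2}$ gives
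\[
\rho(I)^2\ge\frac{M}{2N^2}\,\rho(I')^2\ge4\rho(I')^2 .
\]
So, along a nested sequence of cells containing $j$, the numbers $d_j(I)$ are
distinct and lie in $[q^{-3},1/4]$.

Choose $I_m\supset I_{m-1}\supset\dots\supset I_0$ at random, taking each child
with probability $1/M$. Let $n_g$ and $n_b$ be the numbers of good and bad cells
among $I_1,\dots,I_{m-1}$. Let $n_*$ count the levels $1\le l\le m-1$ at which
the chosen child $I_{l-1}$ contains no time $j$ such that $\mu$ is
$1/K$-uniform on $[x_j,x_j+d_j(I_l)]$.

If $j$ is the first time in $I_0$, then $n_*\le\mathcal N(x_j)$. By
(\ref{orbit}),
\[
\Ex\,e^{c_1n_*}\le M^{-m}(n+1)\Lambda\le\Lambda^9 .
\]
At a bad cell, $n_*$ increases with conditional probability at least $1/M$. By
(\ref{c2}) and successive conditioning, $\Ex\,e^{2c_2n_b-c_1n_*}\le1$. The
Cauchy--Schwarz inequality gives
\[
\Ex\,e^{c_2n_b}\le\Lambda^{9/2}.
\]

Let $\Pi=\prod_{l<m}w(I_l)$. By Lemma~\ref{cell} and (\ref{c2}), we have
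$\Ex\,(\Pi^2e^{c_2n_g})\le1$. Since $n_g+n_b=m-1$, a second application of the
Cauchy--Schwarz inequality gives
\[
\Ex\,\Pi\le\bigl(\Ex\,e^{-c_2n_g}\bigr)^{1/2}
\le\Lambda^3e^{-c_2(m-1)/2}\le3\Lambda^3q^{-9\kappa}.
\]
In the last step we used $M^{m+1}>q$ and the definition of $\kappa$. Finally,
\[
E\le\Lambda^{15}M^m\,\Ex\,\Pi\le3\Lambda^{18}Tq^{-9\kappa}\le Tq^{-8\kappa},
\]
and $T\le2q^{1+\kappa}$.
\end{proof}

\subsection{Flatness}

We finish the proof of Proposition~\ref{flat}. Let $j_0$ be a time closest to
the midpoint of $I_m$, and put $D=\lceil\log^2q\rceil$. Consider the times
$j_0\le j\le j_0+2Dq$. Since $T\ge q^{1+\kappa}/2M$, they fill an interval of
length at most $Tq^{-\kappa/2}$. In particular, they are all central.

Let $\eta\le s\le q^{-1+\kappa}$. By (\ref{bilip}) and Lemma~\ref{gain},
$\rho(I_m)z_j(2s)\le q^{-\kappa}$. Lemma~\ref{harnack} shows that
$z_j(2s)/z_j(s)$ is independent of $j$, up to a factor $1+O(q^{-\kappa/2})$.
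This ratio equals $1+\lambda_j$, where
\[
\lambda_j=\frac{h(\theta_j+2s)-h(\theta_j+s)}{h(\theta_j+s)-h(\theta_j)}
\in[\Lambda^{-2},\Lambda^2].
\]
Since $\Lambda^2q^{-\kappa/2}\to0$, we get
$\log\lambda_j=\log\lambda_{j_0}+o(1)$, uniformly in $j$ and $s$.

Suppose in addition that $s\equiv i\omega$ modulo $1$, with $0\le i<q$. Then the
sum $\sum_{0\le l<D}\log\lambda_{j_0+li}$ telescopes. By (\ref{bilip}), its
modulus is at most $2\log\Lambda=o(D)$. Therefore
\begin{equation}\label{equal}
\lambda_j=1+o(1)\qquad(j_0\le j\le j_0+2Dq).
\end{equation}

Now fix $\varepsilon\in(0,1)$, and take any $\theta$ and any
$r\in[q^{-1+\kappa/2},q^{-1+\kappa}]$. For large $q$ we have
$2/q<\varepsilon r/8$. So we can choose $s$ of the above form in
$[\varepsilon r/8,\varepsilon r/4]$, and $j\in[j_0,j_0+q)$ with
$\theta_j\in[\theta-r-s,\theta-r]$ modulo $1$.

The interval $[\theta-r,\theta+r]$ is covered by $O(1/\varepsilon)$ consecutive
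intervals of length $s$, starting at $\theta_j$. By (\ref{equal}), the
increments of $h$ on them are equal up to a factor $1+o(1)$. Since $h$ is
increasing, it is $(\varepsilon/2+o(1))$-flat at scale $r$. This proves
Proposition~\ref{flat} and the Main Theorem. \qed

\section{Critical Circles}\label{s:cor}

\paragraph{Singularity exponents.}
Let $\underline d(x)$ and $\overline d(x)$ be the lower and upper limits of
$\log\mu[x-r,x+r]/\log r$ as $r\to0$. On a KAM circle, both equal $1$
everywhere.

\begin{coro}\label{points}
If $\Gamma$ is not a KAM circle, then one of the inequalities
\[
\underline d(x)\le1-\delta/4,\qquad\overline d(x)\ge1+\delta/4
\]
holds on a residual subset of the circle.
\end{coro}
\begin{proof}
If $g$ is not minimal, then $\overline d=\infty$ on an open dense set. Suppose
that $g$ is minimal. By the Main Theorem, there are arcs of measure $r\to0$
whose lengths are either all at most $r^{1+\delta/2}$, or all at least
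$r^{1-\delta/2}$. These lengths tend to zero.

A bounded number of iterates of $g$ brings any short arc into a given open set.
This preserves its measure and changes its length by a bounded factor. At the
points of the middle third of the image, the required inequality then holds at
a scale comparable to its length. Apply Baire's theorem.
\end{proof}

\paragraph{Growth of derivatives.}
On a KAM circle the Lipschitz constants of the iterates $g^j$ are bounded.
Otherwise they grow at least like a power along a subsequence.

\begin{coro}\label{growth}
If $\Gamma$ is not a KAM circle, then
\[
\limsup_{j\to\infty}\frac{\log\Lip(g^j)}{\log j}\ge\frac\delta\tau .
\]
\end{coro}
\begin{proof}
Any arc of measure $r$ is covered by three images of any other such arc, under
iterates $g^j$ with $1\le j=O(r^{-\tau})$. So $\Lip(g^j)=O(j^a)$ implies
$\Omega(r)=O(r^{-a\tau})$.
\end{proof}

\begin{coro}\label{ctwo}
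A $C^2$ invariant circle with rotation number of constant type is a KAM circle.
\end{coro}
\begin{proof}
For a $C^2$ circle diffeomorphism with irrational rotation number,
$\log Dg^{q_n}\to0$ uniformly. This is a theorem of Herman and Yoccoz; see
\cite{NT}. For constant type, every $j$ is a sum of $O(\log j)$ denominators,
each used a bounded number of times. Hence $\log\Lip(g^j)=o(\log j)$, and
Corollary~\ref{growth} applies.
\end{proof}

\paragraph{The standard map.}
Fix a Diophantine $\omega$. Let $\mathcal K_\omega$ be the set of parameters
$k$ for which (\ref{std}) has a KAM circle with rotation number $\omega$. It
contains $0$. It is open by the KAM theorem \cite{H2,SZ}. It is bounded, since
there are no invariant circles for $|k|>4/3$ \cite{Ma}.

\begin{coro}
At every boundary point of $\mathcal K_\omega$, the standard map has an
invariant circle with rotation number $\omega$ for which the three assertions
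of the Main Theorem and the conclusions of Corollaries~\ref{points}
and~\ref{growth} hold. If $\omega$ is of constant type, this circle is not
$C^2$.
\end{coro}
\begin{proof}
By Birkhoff's estimate \cite{H2}, the circles for $k\in\mathcal K_\omega$ are
uniformly Lipschitz. They are uniformly bounded because their rotation number
is fixed. A subsequence therefore converges to an invariant circle with the
same rotation number. The limit is not a KAM circle, because
$\mathcal K_\omega$ is open.
\end{proof}

\section{Open Questions}

\begin{itemize}
\item Is the invariant measure of a critical circle of the standard map totally
singular? Is its Hausdorff dimension less than $1$, as it is for the maps in
\cite{GS}?
\item For analytic twist maps, must $h$ and $h^{-1}$ both lose a definite
amount of H\"older regularity? We have shown that at least one of them does.
\item What is the best value of $\delta_0$? Is it attained at a fixed point of
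renormalization?
\item Is there a similar gap for invariant Lagrangian tori of higher dimension?
\end{itemize}

\end{document}
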